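\documentclass[12pt]{article}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{Th}{Theorem}
\newtheorem{Prop}{Proposition}
\newtheorem{Lm}{Lemma}
\theoremstyle{definition}
\newtheorem{Def}{Definition}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\re}{\mathrm{Re}\,}
\newcommand{\oo}{\mathfrak o}

\begin{document}
\title{On extensions of reduced group $C^*$-algebras and spectra of quasi-regular representations.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction.}
For a separable unital $C^*$-algebra $A$, the Brown--Douglas--Fillmore semigroup $\Ext(A)$ consists of the classes of unital embeddings of $A$ into the Calkin algebra. A class is invertible if and only if the embedding has a unital completely positive (ucp) lifting \cite{Arv}. Thus $\Ext(A)$ is a group for nuclear $A$ \cite{CE}, and in particular for the reduced $C^*$-algebra $C^*_r(G)$ of a countable amenable group. Anderson \cite{And} found the first algebra for which $\Ext$ is not a group. The case of $C^*_r(F_2)$ remained open until Haagerup and Thorbj{\o}rnsen \cite{HT} settled it by means of strong convergence of random matrices.

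Their conclusion extends to every non-amenable group whose reduced $C^*$-algebra is MF. This property has been verified for limit groups \cite{LM}, subgroups of right-angled Artin groups \cite{MT} and certain amalgams \cite{Sch}, among others. A related question concerns Kirchberg's local lifting property (LLP). It fails for $C^*_r(G)$ whenever $G$ has a non-amenable hyperlinear subgroup (see \cite{Kir}, \cite{OzQ}). To our knowledge, it has been an open problem whether either of these lifting properties of $C^*_r(G)$ forces $G$ to be amenable, and for $\Ext$ this was unknown even for groups containing a free subgroup. Our main result settles both questions.

\begin{Th}\label{ThMain}
For a countable group $G$ the following conditions are equivalent:\\
$1)$ $G$ is amenable;\\
$2)$ $\Ext(C^*_r(G))$ is a group;\\
$3)$ $C^*_r(G)$ has the local lifting property.
\end{Th}

The proof uses no random matrices and assumes nothing about free subgroups, exactness or finite approximations of $G$. The full group $C^*$-algebra is not considered here; for recent results on its LLP see \cite{FLZ}.

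Our deletion argument resembles the method by which Dudko and Grigorchuk \cite{DG} compare quasi-regular, groupoid and Koopman representations. They observe that a point of the spectrum is detected by a finitely supported test vector, that such a vector can be moved to any isomorphic piece of an orbital graph, and that the pieces which occur with positive frequency contribute to the spectra of the global representations. We move test vectors in this way in Proposition \ref{PropSchreier}. The deletion argument runs in the opposite direction. If the limiting representations of a sequence of finite graphs are tempered, then test vectors contradicting temperedness cannot occupy a positive proportion of the vertices. Hence they can all be deleted (Proposition \ref{PropRemove}).

Several other known ideas enter the proof. Small spectral radius is used to find forests of large degree in a group, as in \cite{GL} and \cite{Thom}. The successive deletion of test vectors resembles arguments about uniform local amenability \cite{BNSWW}, \cite{Elek}. We use the deformation of Pytlik and Szwarc \cite{PS} and let its parameter vary slowly, following Voiculescu's treatment of homotopies in \cite{Voi}. The obstruction to lifting is a trace argument of the kind introduced by Wassermann \cite{Was}.

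The deletion argument has a second application. A countable group $\Gamma$ has the \emph{Akemann--Ostrand property} (AO) if the representation of $\Gamma\times\Gamma$ on $l^2(\Gamma)$ by left and right translations is weakly contained in the regular representation modulo compact operators \cite{AO}. It is \emph{bi-exact} if it is exact and there is a map $\mu:\Gamma\to\mathrm{Prob}(\Gamma)$ with
\begin{equation}\label{EqBi}
\lim_{g\to\infty}\|\mu(sgt)-s\mu(g)\|_1=0\quad\text{for all }s,t\in\Gamma.
\end{equation}
Bi-exact groups have AO (\cite{BO}, Chapter 15). As far as we know, the converse has remained open; see \cite{AD} and \cite{BR} for related discussions.

\begin{Th}\label{ThAO}
There exists a finitely generated exact group with infinite conjugacy classes which has the Akemann--Ostrand property and is not bi-exact.
\end{Th}

\noindent The von Neumann algebra of this group is a solid factor by \cite{OzS}, and it is not biexact by \cite{DP}. Solid factors that are not biexact were obtained in \cite{DP} from Gaussian actions and $q$-Gaussian algebras.

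Theorem \ref{ThMain} is proved in Section \ref{SecMain} and Theorem \ref{ThAO} in Section \ref{SecAO}.

\section{Preliminaries.}
\subsection{Tempered representations and liftings.}
We denote by $\lambda$ the left regular representation of a countable group $G$, as well as its multiples. A unitary representation $\pi$ is \emph{tempered} if $\|\pi(m)\|\leqslant\|\lambda(m)\|$ for all $m\in\mathbb C[G]$. Let $\mathcal P$ be the countable set of elements $m\in\mathbb Q(i)[G]$ with $\lambda(m)\geqslant0$. Then $\pi$ is tempered if and only if $\pi(m)\geqslant 0$ for all $m\in\mathcal P$. If $\pi$ has a cyclic vector $\xi$, it suffices that $(\pi(m)\xi,\xi)\geqslant0$ for all $m\in\mathcal P$.

We use the following standard facts (see \cite{Dix}, \cite{BO}). Temperedness is preserved by restriction, by induction and by taking closed spans of subrepresentations. It can be checked on a subgroup of finite index. A positive definite function in $l^2(G)$ is a coefficient of $\lambda$ (Godement). The tensor product of $\lambda$ with any representation is a multiple of $\lambda$ (Fell).

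A unital $C^*$-algebra has the LLP if every ucp map from it to a quotient of a unital $C^*$-algebra has a ucp lifting on each finite-dimensional operator subsystem. Every ucp map from $C^*_r(G)$ to a matrix algebra is a pointwise limit of maps $a\mapsto J^*(a\otimes1)J$, where $J$ is an isometry into $l^2(G)\otimes\mathcal H$ (\cite{BO}, Section 1.6).

\subsection{Labelled graphs.}\label{SubsecGraphs}
Fix an enumeration $G=\{s_1=e,s_2,\ldots\}$ and put $\nu(s_i)=i$. Fix also an integer $k$ and a finite symmetric set $T\subset G$.

A \emph{labelled graph} is a finite simple graph $\Theta$, with vertex set $V$ and degrees at most $k$, in which every oriented edge $(u,v)$ has a label $t(u,v)\in T$ and $t(v,u)=t(u,v)^{-1}$. Paths are always non-backtracking. The \emph{value} of a path is the product of its labels. Subgraphs are induced, and covers are finite with a constant number of sheets. By residual finiteness of free groups, every finite graph has covers of arbitrarily large girth.

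Join $(x,u)$ to $(x\,t(u,v),v)$ in $G\times V$ for each $x\in G$ and each edge $(u,v)$. The group $G$ acts on the resulting graph by left translations. For $B\subset G$ let $\Theta[B]$ be its subgraph on $B\times V$.

\begin{Def}
We call $\Theta$ \emph{$r$-proper} if the value $g$ of every path of length $l$, $1\leqslant l\leqslant r$, satisfies $\nu(g)>l$.
\end{Def}

For $c\in[0,1]$ and $g\in G$ set $\Phi_c(g)(u,v)=\sum c^{\,l}$, where the sum is over the paths from $u$ to $v$ with value $g$ and length $l<\nu(g)$, and $0^0=1$. Define a $G$-invariant kernel on $G\times V$ by
$$K_c((x,u),(y,v))=\Phi_c(x^{-1}y)(u,v).$$

\begin{Lm}\label{LmForest}
$1)$ If $\Theta$ is $|B|$-proper, then $\Theta[B]$ is a forest, and distinct vertices of one component have distinct first coordinates.\\
$2)$ For every finite $B\subset G$ there is a finite set $B^+\supset B$ with the following property. If $B'\supset B^+$ is finite and $\Theta$ is $|B'|$-proper, then $K_c(p,q)=c^{\,d(p,q)}$ for $p,q\in B\times V$. Here $d$ is the distance in $\Theta[B']$ and $c^\infty=0$.
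\end{Lm}
\begin{proof}
Along a path of length at most $|B|$ in $\Theta[B]$ the first coordinates are distinct. Therefore all paths there are shorter than $|B|$, which gives $1)$.

For $2)$ take $B^+=B(T\cup\{e\})^n$, where $n=\max\nu(B^{-1}B)$. Each path counted in $K_c(p,q)$ lifts to a path from $p$ to $q$ in $\Theta[B']$. Conversely, such a path is shorter than $|B'|$, so by properness it is counted.
\end{proof}

\subsection{Weighted forests.}
Let $\mathcal T$ be a forest with finite components and let $z$ be a function on its edges with values in $[0,\frac12]$. An \emph{orientation} $\oo$ is a choice of a root in each component, and all edges are directed towards the roots. It induces an orientation of every subforest. If $p$ is not a root, let $p^-$ be its parent and $z_p=z(p^-p)$. Define unit vectors in $l^2(\mathcal T)$ by $\zeta_p=\delta_p$ for roots, and otherwise by
\begin{equation}\label{EqZeta}
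\zeta_p=\sqrt{1-z_p^2}\,\delta_p+z_p\zeta_{p^-}.
\end{equation}
They span a dense subspace. By induction, $(\zeta_p,\zeta_q)$ is the product of the weights along the geodesic $[p,q]$, and is zero if there is no such geodesic. The same computation works for weights in $[0,1]$. Hence in Lemma \ref{LmForest}, $2)$ the kernel $K_c$ is positive semidefinite on $B\times V$.

The inner products do not depend on $\oo$. So for any two orientations there is a unitary $U_z(\oo,\oo')$ sending each $\zeta_p^{\oo'}$ to $\zeta_p^{\oo}$, and
\begin{equation}\label{EqCoc}
U_z(\oo,\oo')U_z(\oo',\oo'')=U_z(\oo,\oo'').
\end{equation}
This unitary depends only on the edges with $z\neq0$, their weights and their directions. It fixes $\delta_p$ if no such edge contains $p$.

\begin{Lm}\label{LmU}
For fixed $\oo,\oo'$ the operators $U_z=U_z(\oo,\oo')$ are equal to the identity outside the geodesics joining the two roots of each component. If $p,q$ lie on such a geodesic and $d=d(p,q)$, then
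$$|U_z(p,q)|\leqslant2^{-d},\qquad |U_z(p,q)-U_{z'}(p,q)|\leqslant(2d+2)2^{-d}\max|z-z'|,$$
where the maximum is over the edges meeting $[p,q]$.
\end{Lm}
\begin{proof}
Outside these geodesics the parents agree, so $U_z\delta_p=\delta_p$ by \eqref{EqZeta}. Let $p_0,\ldots,p_n$ be the geodesic from the root of $\oo$ to the root of $\oo'$. Put $z_i=z(p_{i-1}p_i)$ and $z_0=z_{n+1}=0$. Applying \eqref{EqZeta} for both orientations gives
$$U_z\delta_{p_i}=-z_{i+1}\delta_{p_{i+1}}+\sum_{j\leqslant i}\sqrt{1-z_{i+1}^2}\;z_iz_{i-1}\cdots z_{j+1}\sqrt{1-z_j^2}\;\delta_{p_j}.$$
Both estimates follow.
\end{proof}
\noindent Each row and each column of $U_z$ has at most two nonzero entries at a given distance $d$. The Schur test therefore gives $\|U_z-U_{z'}\|\leqslant C\|z-z'\|_\infty$. Here and below $C$ denotes absolute constants.

\section{Proof of Theorem \ref{ThMain}.}\label{SecMain}
The theorem follows from three propositions. We state them, deduce the theorem, and prove them in Subsections \ref{SubsecRemove}--\ref{SubsecAlmost}.

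\begin{Def}
Let $m\in\mathcal P$, $c\in[0,1]$, and let $B\subset G$ be finite. A labelled graph is \emph{$\epsilon$-positive for $(m,c,B)$} if
$$\re(K_c\lambda(m)b,b)\geqslant-\epsilon\|b\|^2\quad\text{for all }b\in l^2(B\times V).$$
\end{Def}

\begin{Prop}\label{PropRemove}
Let $\Theta_j$ be $r_j$-proper labelled graphs with $N_j$ vertices, where $r_j\to\infty$. Put
$$\psi_j(g)=\frac1{N_j}\sum_{u,v}\Phi_1^{\Theta_j}(g)(u,v)$$
and assume that $\limsup_j\psi_j\in l^2(G)$. Fix $\epsilon,\delta>0$ and finitely many triples $(m,c,B)$. Then for all large $j$ one can delete at most $\delta N_j$ vertices of $\Theta_j$ so that the remaining graph is $\epsilon$-positive for all these triples.
\end{Prop}

\begin{Prop}\label{PropNoLift}
Let $k=10^4$. Every $k$-regular labelled graph has a cover, with $N$ vertices say, which has the following property. For any set $W$ of at least $\frac{24}{25}N$ of its vertices there is no ucp map $\theta:C^*_r(G)\to\mathcal B(l^2(W))$ such that
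\begin{equation}\label{EqLift}
\re\big(\theta(\lambda(t(u,v)))\delta_v,\delta_u\big)>\tfrac13\quad\text{for all edges }(u,v)\text{ with }u,v\in W.
\end{equation}
\end{Prop}

For the third statement fix a symmetric subadditive length function $|\cdot|:G\to\mathbb Z_+$ with finite balls $B_R$ and with $T\subset B_1$.

\begin{Prop}\label{PropAlmost}
For every $a\in\mathbb N$ and $\epsilon>0$ there are $r\in\mathbb N$ and finite sets $B\subset G$, $I\subset[0,\frac12]$ with the following property. For every $r$-proper labelled graph $\Theta$ there are unitaries $\tau(g)$, $g\in G$, on $l^2(G\times V)$ such that:\\
$1)$ each $\tau(g)-\lambda(g)$ has finite rank, and $\|\tau(g)\tau(h)-\tau(gh)\|\leqslant\epsilon$ for $g,h\in B_a$;\\
$2)$ $(\tau(t(u,v))\delta_{(e,v)},\delta_{(e,u)})=\frac12$ for every edge $(u,v)$;\\
$3)$ if $m\in\mathcal P$ is supported in $B_a$, $\|m\|_1\leqslant a$, and $\Theta$ is $\epsilon$-positive for $(m,c,B)$ for all $c\in I$, then $\re\tau(m)\geqslant-(2k+1)\epsilon$.
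\end{Prop}

\begin{proof}[{\bf Proof of Theorem \ref{ThMain}}]
If $G$ is amenable, then $C^*_r(G)$ is nuclear, and $2)$ and $3)$ follow from \cite{CE} and \cite{Arv}. Let $G$ be non-amenable and put $k=10^4$. Taking a convolution power in Kesten's criterion, we find a symmetric probability measure $\mu$ with finite support $T$ and rational values such that
$$k\|\lambda(\mu)\|\leqslant\tfrac1{100}.$$
Represent $\mu$ as the uniform distribution on a finite list of elements, with repetitions allowed.

For $j\geqslant3$ take a finite $k$-regular graph of girth greater than $j$ and fix a direction on each edge. Form the disjoint union of copies of this graph, one for each assignment of entries of the list to the edges. Let $\Theta_j^0$ be the cover of this labelled graph given by Proposition \ref{PropNoLift}, and let $N_j$ be its number of vertices. A path of length $l\leqslant j$ in the original graph has distinct edges, so its value has law $\mu^{*l}$. Thus $\Theta^0_j$ has at most $N_jk^l\mu^{*l}(g)$ paths of length $l\leqslant j$ and value $g$. Also $\|k^l\mu^{*l}\|_2\leqslant100^{-l}$.

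Delete the initial vertex of every path whose length $l$ and value $g$ satisfy $\nu(g)\leqslant l\leqslant j$. This removes at most $N_j\sum_l l\,100^{-l}<N_j/50$ vertices. The remaining graph $\Theta_j$ is $j$-proper, and
$$\limsup_j\psi_j\leqslant\tfrac{50}{49}\sum_{l\geqslant0}k^l\mu^{*l}\in l^2(G).$$

Write $\mathcal P=\{m_1,m_2,\ldots\}$. For each $n$ choose $a\geqslant n$ such that $m_1,\ldots,m_n$ are supported in $B_a$ and have $l^1$-norm at most $a$. Let $r,B,I$ be given by Proposition \ref{PropAlmost} for this $a$ and $\epsilon=1/n$. Apply Proposition \ref{PropRemove} with $\delta=\frac1{50}$ to the triples $(m_i,c,B)$, where $i\leqslant n$ and $c\in I$. For some $j\geqslant r$ we obtain a subgraph of $\Theta_j$ which is $\frac1n$-positive for all of them. Its vertex set $W_n$ contains at least $\frac{24}{25}$ of the vertices of $\Theta^0_j$. Let $\tau_n$ be the corresponding map from Proposition \ref{PropAlmost}, and put
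$$\tau=\bigoplus_n\tau_n\quad\text{on}\quad\mathcal H=\bigoplus_nl^2(G\times W_n).$$

The operators $\tau_n(g)\tau_n(h)-\tau_n(gh)$ have finite rank and tend to zero in norm. So $\tau$ defines a unitary representation $\dot\tau$ of $G$ in the Calkin algebra of $\mathcal H$. For every $n$ the operator $\tau_n(m_i)$ is positive modulo finite rank, and $\re\tau_n(m_i)\geqslant-(2k+1)/n$ for $n\geqslant i$. Hence $\dot\tau(m_i)\geqslant0$ for all $i$, and $\dot\tau$ extends to a unital $*$-homomorphism of $C^*_r(G)$. It is injective, because $\tau_1$ agrees with $\lambda$ modulo compact operators and $C^*_r(G)$ contains no nonzero compact operator.

Suppose that $\dot\tau$ has a ucp lifting on the operator system spanned by $1$ and $\lambda(T)$. By Arveson's extension theorem the lifting extends to a ucp map $\theta:C^*_r(G)\to\mathcal B(\mathcal H)$, and $\theta(\lambda(t))-\tau(t)$ is compact for $t\in T$. By Proposition \ref{PropAlmost}, $2)$, the compression of $\theta$ to $l^2(\{e\}\times W_n)$ satisfies \eqref{EqLift} for large $n$. This contradicts Proposition \ref{PropNoLift}. So $\dot\tau$ is not invertible in $\Ext(C^*_r(G))$, and $C^*_r(G)$ does not have the LLP.
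\end{proof}

\subsection{Deleting test vectors.}\label{SubsecRemove}
\begin{proof}[{\bf Proof of Proposition \ref{PropRemove}}]
Regard $b\in l^2(B\times V)$ as a function $V\to\mathbb C^B$. The form $\re(K_c\lambda(m)b,b)$ is given by a Hermitian block matrix $H(u,v)$. Only paths of bounded length enter this matrix. Hence $\sum_v\|H(u,v)\|\leqslant C_0$, with one constant $C_0>0$ for all labelled graphs and all the given triples. Put $L=2C_0/\epsilon$.

We first show that a graph which is not $\epsilon$-positive carries a nonzero vector $b$ such that
\begin{equation}\label{EqFlat}
(Hb,b)\leqslant-\tfrac\epsilon2\|b\|^2\quad\text{and}\quad e^{-L}\leqslant\|b(u)\|\leqslant1\ \text{ whenever }b(u)\neq0.
\end{equation}
Let $f$ be a unit vector with $(Hf,f)<-\epsilon$. For $s\in\mathbb R$ let $f_s$ be its restriction to the set $\{u:s\leqslant\log\|f(u)\|<s+L\}$. Then $\frac1L\int\|f_s\|^2ds=1$. Since $\alpha\beta|\log(\alpha/\beta)|\leqslant\frac12(\alpha^2+\beta^2)$ for $\alpha,\beta>0$, we have
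$$\Big|\frac1L\int(Hf_s,f_s)\,ds-(Hf,f)\Big|\leqslant\frac1L\sum_{u,v}\|H(u,v)\|\frac{\|f(u)\|^2+\|f(v)\|^2}2\leqslant\frac\epsilon2.$$
So a multiple of some $f_s$ satisfies \eqref{EqFlat}.

Now start with $\Theta_j$. As long as the current graph fails to be $\epsilon$-positive for one of the triples, choose a vector satisfying \eqref{EqFlat} and delete its support from the vertex set. The process terminates. Suppose that for infinitely many $j$ it deletes more than $\delta N_j$ vertices. After passing to a subsequence, a single triple $(m,c,B)$ accounts for at least $\delta'N_j$ of them, where $\delta'>0$ is fixed. Let $b_i$ be the vectors used for this triple, and let $K_c^{(i)}$ be the kernels of the graphs on which they were chosen. Put
$$Z_j=\sum_i\|b_i\|^2\geqslant e^{-2L}\delta'N_j,\qquad\varphi_j(g)=\frac1{Z_j}\sum_i(K_c^{(i)}\lambda(g)b_i,b_i).$$
The supports of the $b_i$ are disjoint, their entries have modulus at most $1$, and a path in a subgraph is a path in $\Theta_j$. Therefore
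$$|\varphi_j(g)|\leqslant\frac{e^{2L}}{\delta'}\sum_{x,y\in B}\psi_j(x^{-1}gy).$$
Consequently a subsequence of $\varphi_j$ converges pointwise to a function $\varphi\in l^2(G)$.

For $f\in\mathbb C[G]$ the invariance of the kernels gives
$$\varphi_j(f^*f)=\frac1{Z_j}\sum_i(K_c^{(i)}\lambda(f)b_i,\lambda(f)b_i).$$
For large $j$ this is nonnegative by Lemma \ref{LmForest}, since subgraphs of $\Theta_j$ are $r_j$-proper. Thus $\varphi$ is positive definite. By Godement's theorem it is a coefficient of $\lambda$, so $\varphi(m)\geqslant0$. But \eqref{EqFlat} gives $\re\varphi(m)\leqslant-\epsilon/2$, a contradiction.
\end{proof}

\subsection{An obstruction to lifting.}\label{SubsecNoLift}
\begin{proof}[{\bf Proof of Proposition \ref{PropNoLift}}]
For a family $(\xi_u)_{u\in V}$ of nonnegative unit vectors in $l^2(G)$ put
$$\kappa(u,v)=(\lambda(t(u,v))\xi_v,\xi_u)\in[0,1].$$
Call the family \emph{coherent} if the mean of $\kappa$ over the oriented edges exceeds $\frac15$. If there is no coherent family, take the trivial cover. Otherwise fix a coherent family supported in a finite set $D\subset G$. Choose an integer $n$ with $|D|^{1/n}\leqslant\frac32$, take a cover of girth greater than $2n$, and lift the family to it.

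Suppose that $W$ and $\theta$ satisfy \eqref{EqLift}. At least $\frac9{10}$ of the $kN$ oriented edges have both ends in $W$. The inequalities \eqref{EqLift} are strict, so we may assume that $\theta(a)=J^*(a\otimes1)J$. Then the vectors $\eta_u=J\delta_u\in l^2(G,\mathcal H)$, $u\in W$, are orthonormal, and
$$\re(\lambda(t(u,v))\eta_v,\eta_u)>\tfrac13$$
for the edges in $W$. Put $\xi'_u(x)=\|\eta_u(x)\|$ for $u\in W$, and $\xi'_u=\delta_e$ for the other vertices. This family has mean at least $\frac3{10}$, so it is coherent. This rules out the first case.

In the second case consider the orthonormal vectors $\eta_u\otimes\xi_u$. The unitary $\delta_y\otimes h\otimes\delta_x\mapsto\delta_x\otimes(\delta_{x^{-1}y}\otimes h)$ intertwines $\lambda\otimes1\otimes\lambda$ with $\lambda\otimes1$. It carries these vectors to orthonormal vectors $\omega_u\in l^2(G,\mathcal H')$ supported in $D$. Summing over the oriented edges in $W$, we get
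\begin{equation}\label{EqLower}
S:=\sum_{(u,v)}\re(\lambda(t(u,v))\omega_v,\omega_u)\geqslant\frac13\sum_{(u,v)}\kappa(u,v)\geqslant\frac13\Big(\frac15-\frac1{10}\Big)kN=\frac{kN}{30}.
\end{equation}

Let $A$ be the adjacency matrix of the graph on $D\times W$ in which $(x,u)$ is joined to $(t(u,v)^{-1}x,v)$. Let $Q$ be the Gram matrix of the vectors $\omega_u(x)$. Then $S=\Tr(AQ)$ and $\Tr\,Q=|W|$. For each $x$ the map $\delta_u\mapsto\omega_u(x)$ is a contraction, because the $\omega_u$ are orthonormal. Hence $\|Q\|\leqslant|D|$.

The graph on $D\times W$ has degrees at most $k$ and girth greater than $2n$. Comparison with the $k$-regular tree gives $\Tr\,A^{2n}\leqslant|D||W|(2\sqrt k)^{2n}$. By Jensen's inequality for the state $\Tr(\cdot\,Q)/|W|$,
$$\frac S{|W|}\leqslant\Big(\frac{\Tr(A^{2n}Q)}{|W|}\Big)^{1/2n}\leqslant2|D|^{1/n}\sqrt k\leqslant300.$$
This contradicts \eqref{EqLower}, since $k/30>300$.
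\end{proof}

\subsection{Almost representations.}\label{SubsecAlmost}
\begin{proof}[{\bf Proof of Proposition \ref{PropAlmost}}]
Let $M$ be a large integer, to be chosen in terms of $a$ and $\epsilon$, and let $L=M^2$. Let $\chi:\mathbb Z\to[0,\frac12]$ be equal to $\frac12$ for $i\leqslant1$, equal to $0$ for $i\geqslant L+1$, and linear in between. Put $I=\chi(\mathbb Z)$ and $B=B_{L+M}$. Choose $R$ with $B_R\supset(B_{L+M+a})^+$ and put $r=|B_{R+2a}|$.

For $p=(x,u)$ write $|p|=|x|$. Give the edge $pq$ the weight
$$z(pq)=\chi(\max\{|p|,|q|\}).$$
It vanishes outside $\Theta[B_L]$. By Lemma \ref{LmForest} the forest $\Theta[B_{R+2a}]$ has an orientation $\oo$ for which all the vertices $(e,u)$ are roots. Let $\mathcal T$ be the forest $\Theta[B_R]$, with the remaining points of $G\times V$ added as isolated vertices. For $|g|\leqslant2a$ the translate $g\oo$ induces an orientation of $\mathcal T$, and we define
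$$\tau(g)=U_z(\oo,g\oo)\lambda(g).$$
For the other $g$ put $\tau(g)=\lambda(g)$.

$1)$ The operator $U_z(\oo,g\oo)$ is the identity outside the finite set $B_L\times V$. For $g,h\in B_a$ the translated weight $gz$ is supported in $\mathcal T$, and
$$\tau(g)\tau(h)=U_z(\oo,g\oo)\,U_{gz}(g\oo,gh\oo)\,\lambda(gh).$$
Since $\|gz-z\|_\infty\leqslant a/L$, Lemma \ref{LmU} and \eqref{EqCoc} give $\|\tau(g)\tau(h)-\tau(gh)\|\leqslant Ca/L$.

$2)$ Let $t=t(u,v)$. The vertex $(t,v)$ is a root of $t\oo$, so $\tau(t)\delta_{(e,v)}=\zeta^{\oo}_{(t,v)}$. Also $\delta_{(e,u)}=\zeta^{\oo}_{(e,u)}$. The inner product of these vectors is the weight of the edge joining $(e,u)$ and $(t,v)$, which is $\frac12$.

$3)$ For $i>-M$ let $P_i$ be the projection onto $l^2(\{p:i\leqslant|p|<i+M\})$. Then $\frac1M\sum_iP_i=1$. Let $g\in B_a$. Passing from $\tau(g)$ to $\frac1M\sum_iP_i\tau(g)P_i$ multiplies the entry $\tau(g)(p,q)=U_z(p,gq)$ by $\max\{0,1-\big||p|-|q|\big|/M\}$. Moreover $\big||p|-|q|\big|\leqslant d(p,gq)+a$. By Lemma \ref{LmU} and the Schur test,
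\begin{equation}\label{EqLoc}
\Big\|\tau(g)-\frac1M\sum_iP_i\tau(g)P_i\Big\|\leqslant\frac{Ca}M.
\end{equation}

For $i>L$ we have $P_i\tau(m)P_i=P_i\lambda(m)P_i\geqslant0$. Let $i\leqslant L$ and put $c=\chi(i)$. Write $U_c$ for the unitary associated with the constant weight $c$ on $\mathcal T$. If $i\leqslant|p|<i+M$, then $|z-c|\leqslant(M+d+1)/L$ on the edges meeting a geodesic of length $d$ that starts at $p$. Lemma \ref{LmU} therefore gives
\begin{equation}\label{EqConst}
\|P_i(U_z(\oo,g\oo)-U_c(\oo,g\oo))\|\leqslant C/M.
\end{equation}

From now on the vectors $\zeta$ refer to the constant weight $c$. Let $f=P_if$. Substitute
$$\delta_p=(\zeta^{\oo}_p-c\,\zeta^{\oo}_{p^-})/\sqrt{1-c^2},$$
or $\delta_p=\zeta_p^{\oo}$ for roots, to write $f=\sum_pb(p)\zeta^{\oo}_p$. The function $b$ is supported in $B\times V$, and $\|b\|^2\leqslant2k\|f\|^2$ by the Schur test. The edges $p^-p$ used here and their translates by $g$ lie in $\mathcal T$. So the same substitution for the orientation $g\oo$ gives $\lambda(g)f=\sum_pb(p)\zeta_{gp}^{g\oo}$. By Lemma \ref{LmForest}, $2)$,
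$$(U_c(\oo,g\oo)\lambda(g)f,f)=\sum_{p,q}c^{\,d(p,gq)}\,b(q)\overline{b(p)}=(K_c\lambda(g)b,b).$$
Multiply by $m(g)$ and sum over $g$. Using \eqref{EqConst} and the $\epsilon$-positivity of $\Theta$, we obtain $P_i\,\re\tau(m)P_i\geqslant-(2k\epsilon+Ca/M)P_i$. Together with \eqref{EqLoc} this yields
$$\re\tau(m)\geqslant-2k\epsilon-Ca^2/M.$$
It remains to choose $M$ so that the error terms here and in $1)$ are at most $\epsilon$.
\end{proof}

\section{Application to the Akemann--Ostrand property.}\label{SecAO}
Let a countable group $\Delta$ act on a countable set $Y$, and let $\rho_Y$ be the permutation representation. Represent the Calkin algebra of $l^2(Y)$ faithfully on a Hilbert space. Then $\rho_Y$ gives a unitary representation $\pi$ of $\Delta$ on that space. The algebra $l^\infty(Y)/c_0(Y)$ gives a covariant spectral measure $E$ on $\partial Y=\beta Y\setminus Y$. For $Y'\subset Y$ we regard $\partial Y'$ as a clopen subset of $\partial Y$.

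Let $\Lambda<\Delta$. Call a $\Lambda$-invariant Borel set $Z\subset\partial Y$ \emph{$\Lambda$-tempered} if the representation of $\Lambda$ on the range of $E(Z)$ is tempered. This property passes to invariant Borel subsets and to countable unions.

\begin{Lm}\label{LmCrit}
Let $Z\subset\partial Y$ be a $\Lambda$-invariant Borel set.\\
$1)$ If $Z$ is $\Lambda$-tempered and $\gamma Z\cap Z=\emptyset$ for all $\gamma\in\Delta\setminus\Lambda$, then $\Delta Z$ is $\Delta$-tempered.\\
$2)$ Suppose that for every finite $\Sigma\subset\Lambda$ and every $\epsilon>0$ there are a set $Y'\subset Y$ with $Z\subset\partial Y'$ and unit vectors $\xi_y\in l^2(\Lambda)$, $y\in Y$, such that $\|\xi_{\gamma y}-\lambda(\gamma)\xi_y\|\leqslant\epsilon$ for $y\in Y'$ and $\gamma\in\Sigma$. Then $Z$ is $\Lambda$-tempered.
\end{Lm}
\begin{proof}
In $1)$ the representation on the range of $E(\Delta Z)$ is induced from the one on the range of $E(Z)$. In $2)$ the isometry $\delta_y\mapsto\xi_y\otimes\delta_y$ intertwines $\rho_Y(\gamma)$ and $(\lambda\otimes\rho_Y)(\gamma)$ on $l^2(Y')$ up to $\epsilon$. By Fell's principle, $\|\rho_Y(m)1_{Y'}\|\leqslant\|\lambda(m)\|+\epsilon\|m\|_1$ for every $m$ supported in $\Sigma$.
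\end{proof}

\subsection{A Schreier graph tempered at infinity.}
A labelling by free generators and their inverses is \emph{reduced} if the edges leaving each vertex have distinct labels. In a Schreier graph the edge $(u,v)$ has label $t$ when $u=tv$.

\begin{Prop}\label{PropSchreier}
There is a transitive action of a finitely generated free group $F$ on an infinite set $X$ such that:\\
$1)$ every nontrivial element of $F$ fixes at most one point;\\
$2)$ the Schreier graph contains disjoint finite subgraphs $\Theta_n$, $n\geqslant1$, each with at least twice as many edges as vertices;\\
$3)$ $\partial X$ is $F$-tempered.
\end{Prop}
\begin{proof}
Take a sequence of $6$-regular Lubotzky--Phillips--Sarnak graphs $Y_j$ with $N_j\to\infty$ vertices \cite{LPS}. Their girths tend to infinity, and their diameters are bounded by a constant multiple of their girths. By Osajda's theorem (\cite{Osa}, Theorem 2.7), a subsequence has a reduced labelling over a finite alphabet with the following property: the label of a path of length at least $\frac16\mathrm{girth}(Y_j)$ in $Y_j$ is not the label of any other path in $\bigsqcup_iY_i$.

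Add to the label of each edge a second coordinate, chosen independently and uniformly from $\{1,\ldots,6\}$. Osajda's property is preserved. Let $F$ be freely generated by the new alphabet and one more letter $w$. Enumerate $F$ in order of word length. Then graphs with reduced labellings are $r$-proper for every $r$.

The number $N_j^2\sum_{|g|=l}\psi_j(g)^2$ counts the pairs of paths of length $l$ in $Y_j$ with equal labels. Fix $l\geqslant1$ and let $j$ be large. At most $N_j^2\cdot6\cdot5^{l-1}$ pairs have equal original labels, and only $O_l(N_j)$ of them share an edge. For each of the other pairs the second coordinates agree with probability $6^{-l}$. So the expectation of $\sum_{|g|=l}\psi_j(g)^2$ is at most $(5/6)^{l-1}+o(1)$. Hence for some $l_j\to\infty$ and all large $j$ we can choose the labels so that $\sum_{|g|\leqslant l_j}\psi_j(g)^2\leqslant8$. Along a subsequence, $\psi_j$ converges pointwise to a function in $l^2(F)$.

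Write $\mathcal P=\{m_1,m_2,\ldots\}$ for the group $F$. Apply Proposition \ref{PropRemove} with $\delta=\frac16$ and $\epsilon=\frac1n$ to the triples $(m_i,1,\{e\})$, $i\leqslant n$. We obtain subgraphs of $Y_{j_n}$, where $j_1<j_2<\ldots$, with at least $2N_{j_n}$ edges. Let $\Theta_n$ be a component of the $n$-th subgraph with at least twice as many edges as vertices. Then
\begin{equation}\label{EqPos}
\re\Phi^{\Theta_n}_1(m_i)\geqslant-\tfrac1n\quad\text{for }i\leqslant n.
\end{equation}
Take a ray with vertices $0,1,2,\ldots$ and edges labelled by $w$, and identify one vertex of $\Theta_n$ with $n^2$. Complete the result to a Schreier graph $X$ by attaching branches of the Cayley tree of $F$. Part $2)$ is clear.

Suppose that a nontrivial element fixes $x$ and $y$. After conjugation we may assume that it is cyclically reduced. It labels closed paths at $x$ and at $y$, and these avoid the attached branches. The first path contains a simple cycle as a subpath, and this cycle lies in some $\Theta_n$. The corresponding subpath of the second path has no letter $w$, so it lies in some $\Theta_{n'}$. By Osajda's property the two subpaths coincide. Thus $x=y$, which proves $1)$.

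Let $\Theta$ be the set of vertices of all the $\Theta_n$. Deleting the edges of these graphs leaves a forest, and each component of it embeds in the Cayley tree. A vector supported far from $\Theta$ can therefore be moved to that tree. This gives $\|\rho_X(m)1_{X'}\|\leqslant\|\lambda(m)\|$, where $X'$ is the complement of a sufficiently large neighbourhood of $\Theta$. Hence $\partial X\setminus F\partial\Theta$ is $F$-tempered.

The distances between the graphs $\Theta_n$ tend to infinity. So $1_\Theta\rho_X(m_i)1_\Theta$ equals $\bigoplus_n\Phi_1^{\Theta_n}(m_i)$ up to finite rank, and by \eqref{EqPos} it is positive modulo compact operators. Thus every vector in the range of $E(\partial\Theta)$ generates a tempered representation. These representations span the range of $E(F\partial\Theta)$, which proves $3)$.
\end{proof}

\subsection{Proof of Theorem \ref{ThAO}.}
Let $F$ and $X$ be as in Proposition \ref{PropSchreier}. Fix $o\in X$ and let $H$ be its stabilizer. Let $A$ be the free product of groups $\langle a_x\rangle$ of order two, indexed by $x\in X$, and put
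$$\Gamma=A\rtimes F,\qquad fa_xf^{-1}=a_{fx}.$$
The group $\Gamma$ is generated by $F$ and $a_o$. It is exact, being an extension of a free group by a virtually free group (see \cite{BO}). It has infinite conjugacy classes because $A$ and $F$ do.

\paragraph*{The group $\Gamma$ is not bi-exact.}
Suppose that $\mu$ satisfies \eqref{EqBi}. Let $\mu_x$ be the image of $\mu(a_x)$ in $\mathrm{Prob}(F)$. Then $\|\mu_{tx}-t\mu_x\|_1\to0$ as $x\to\infty$, for each $t\in F$. For a letter $t$ let $F_t$ be the set of reduced words beginning with $t$. We have $F=F_t\sqcup tF_{t^{-1}}$. So for the edges $(u,v)$ of $\Theta_n$, with $t=t(u,v)$,
$$\mu_u(F_t)+\mu_v(F_{t^{-1}})=1+o(1)\quad\text{uniformly as }n\to\infty.$$
Sum this over the unoriented edges of $\Theta_n$. The left side is at most the number of vertices, since the sets $F_t$ are disjoint and the labelling is reduced. This contradicts Proposition \ref{PropSchreier}, $2)$.

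\paragraph*{The group $\Gamma$ has AO.}
Let $\Delta=\Gamma\times\Gamma$ act on $\Gamma$ by $(s,t)g=sgt^{-1}$. We must show that $\partial\Gamma$ is $\Delta$-tempered. Every $g\in\Gamma$ has unique expressions
$$g=a_{x_1}\cdots a_{x_l}f=fa_{y_1}\cdots a_{y_l},\qquad f\in F,\quad x_i\neq x_{i+1},\quad y_i=f^{-1}x_i.$$
Extend the functions $l$, $f$, $x_1$, $y_l$ continuously to $\beta\Gamma$ (the last two to the set $\{1\leqslant l<\infty\}$), with values in the one-point compactifications of $\mathbb Z_+$, $F$ and $X$.

\emph{Step 1. The set $\{l=\infty\}$ is $\Delta$-tempered.} The group $F$ acts freely on pairs of distinct points of $X$. So there is a function $\sigma$ from such pairs to $F$ with $\sigma(sx,sy)=s\sigma(x,y)$. For $l(g)>N$ put
\begin{equation}\label{EqSplit}
\xi_g=\frac1{\sqrt N}\sum_{i=1}^N\delta_{(p_i,\,g^{-1}p_i)},\qquad p_i=a_{x_1}\cdots a_{x_{i-1}}\sigma(x_i,x_{i+1}).
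\end{equation}
Multiplying $g$ on the left by $s\in F$ replaces each $p_i$ by $sp_i$. Multiplying it on the left by $a_x$ replaces $p_i$ by $a_xp_i$, apart from a shift of the indices by one. Multiplying it on the right by a fixed element does not change $p_1,\ldots,p_N$ when $l(g)$ is large. Hence $\|\xi_{\gamma g}-\lambda(\gamma)\xi_g\|=O_\gamma(N^{-1/2})$ for large $l(g)$, and Lemma \ref{LmCrit}, $2)$ applies.

\emph{Step 2. The set $\{f=\infty\}$ is $(F\times F)$-tempered.} Use the vectors $N^{-1/2}\sum_{i=1}^N\delta_{(p_i,f^{-1}p_i)}$, where now $p_i$ is the prefix of length $i$ of the reduced word $f$. The same argument applies.

\emph{Step 3.} For $n\geqslant1$ let $Z_n=\{l=n,\ x_1=y_n=\infty\}$. This set is invariant under $F\times F$, and we claim that it is $(F\times F)$-tempered. For $n\geqslant2$ the group $F\times F$ acts freely on $\{g:l(g)=n\}$, so Lemma \ref{LmCrit}, $2)$ applies with $\epsilon=0$.

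For $n=1$, the set $Z_1$ is contained in the union of $\{f=\infty\}$ and the $(F\times F)$-translates of $\partial\{a_x:x\in X\}$. The latter set is tempered for the diagonal subgroup of $F\times F$, by Proposition \ref{PropSchreier}, $3)$. It is disjoint from its translates by the other elements of $F\times F$, since these change $f$. The claim follows from Lemma \ref{LmCrit}, $1)$ and Step 2.

A nontrivial element of $A\times A$ increases $l$ at every point of $Z_n$, because no cancellation is possible there. So $\Delta Z_n$ is $\Delta$-tempered by Lemma \ref{LmCrit}, $1)$.

\emph{Step 4. The set $\Delta\partial F$ is $\Delta$-tempered.} Suppose that $(u,v)\in A\times A$ is nontrivial and that $ufv^{-1}\in F$ for at least two elements $f\in F$. Then $u=fvf^{-1}$ for these $f$. By Proposition \ref{PropSchreier}, $1)$, the word $v$ has only one letter. Thus
\begin{equation}\label{EqOne}
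u=a_x,\quad v=a_y,\quad\text{and}\quad fy=x\ \text{ for all these }f.
\end{equation}
The set $\{f:fy=x\}$ is an $(F\times F)$-translate of $H$. Hence $Z=\partial F\setminus(F\times F)\partial H$ is disjoint from its translates by $\Delta\setminus(F\times F)$. By Step 2 and Lemma \ref{LmCrit}, $1)$, the set $\Delta Z$ is $\Delta$-tempered.

Now suppose that $\gamma=(us,vt)$, with $u,v\in A$ and $s,t\in F$, maps a point of $\partial H$ into $\partial H$. Then $sht^{-1}\in H$ for infinitely many $h\in H$. By Proposition \ref{PropSchreier}, $1)$, this forces $s,t\in H$. By \eqref{EqOne} and the same property, either $u=v=e$ or $u=v=a_o$. So $\gamma$ belongs to
$$\Lambda=(H\times H)\times\langle(a_o,a_o)\rangle.$$
The set $\partial H$ is $\Lambda$-invariant. It is $\Lambda$-tempered by Step 2, since $H\times H$ has index two in $\Lambda$. Lemma \ref{LmCrit}, $1)$ shows that $\Delta\partial H$ is $\Delta$-tempered, which completes Step 4.

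Finally, consider a point of $\partial\Gamma$ with $1\leqslant l<\infty$. If $x_1$ or $y_l$ is finite, then multiplication by $a_{x_1}$ on the left or by $a_{y_l}$ on the right decreases $l$. Therefore
$$\partial\Gamma=\{l=\infty\}\cup\Delta\partial F\cup\bigcup_{n\geqslant1}\Delta Z_n.$$
This is a countable union of $\Delta$-tempered sets, and Theorem \ref{ThAO} is proved.\qed

\end{document}
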